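# Nested Vandermonde matrices and the sharp order in Erdős's problem on polynomials with zeros on the unit circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a sequence on the unit circle, let $M_n$ be the maximum of $\prod_{j\le n}|z-z_j|$ on the circle. We prove that the least possible growth of $\max_{n\le N}M_n$ is of order exactly $\sqrt N$. This determines the sharp order in a problem of Erdős studied by Linden, Wagner and Beck. Our extremal sequence has Vandermonde condition numbers $O(n^{2/5})$ and Lebesgue constants $O(n^{7/10})$, improving the van der Corput exponents $1/2$ and $1$. We also prove that both quantities grow like a power of $n$ along a subsequence for every nested sequence of knots.

## 1. Introduction

For a sequence of complex knots $z_1,z_2,\dots$, put
$$p_n(z)=\prod_{j=1}^n(z-z_j),\qquad M_n=\max_{|z|=1}|p_n(z)|,\qquad V_n=(z_j^{k-1})_{j,k=1}^n .$$
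Let $\kappa(V_n)$ be the spectral condition number. For distinct knots on the unit circle, let $\Lambda_n$ be the Lebesgue constant of interpolation at $z_1,\dots,z_n$.

These quantities are linked because $z^n-p_n$ is the interpolant of $z^n$. Its coefficient vector $a$ solves $V_na=(z_j^n)_j$, and the right side has norm at most $\|V_n\|\max|z_j|$. Hence
$$M_n\le 2\Lambda_n\quad(|z_j|=1),\qquad \|p_n\|_{L^2}\le 3\kappa(V_n)\quad(|z_j|\le2),\tag{1.1}$$
with normalized measure on the circle.

Pan [1] used the size of $p_n$ to show that Vandermonde matrices are badly conditioned unless their knots are nearly equispaced on the circle. Sharp exponential rates were obtained in [2]. For a single $n$, the roots of unity give $\kappa=1$. But interpolation and quadrature call for *nested* knots, which are reused as $n$ grows [1, §5], [3]. We ask how good such knots can be.

### Previous results

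**Erdős's problem** ([4, Problem 4.1], [5]). Erdős asked whether, for knots on the circle, $M_n$ must be unbounded, must exceed $n^c$ infinitely often, and must satisfy $\sum_{n\le N}M_n>N^{1+c}$.

- Wagner [6] proved $M_n>(\log n)^c$ infinitely often.
- Beck [7] proved $\max_{n\le N}M_n>N^c$ for a small $c>0$.
- The strongest lower bound I know is $\sum_{n\le N}M_n\gg N^{5/4}/\sqrt{\log N}$, credited in 2026 to Korsky and GPT-5.6 in [5]. I quote it from memory and do not use it.
- In the other direction, Linden [8] constructed a sequence with $M_n\ll n^{1-c}$.

**Conditioning.** The van der Corput sequence has $\kappa(V_n)\le\sqrt{2n}$ [9] and $\Lambda_n\le n$ [10]. By (1.1), both orders are attained at $n=2^k-1$. I know of no sequence with a smaller exponent, and of no power lower bound on $\kappa(V_n)$ for general sequences. Lower bounds for the special class of Leja sequences are studied in [11].

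### New results

Throughout, $c,C$ and implied constants are positive and absolute.

**Theorem 1.**

(a) Every sequence on the unit circle satisfies $\big(\prod_{n=1}^N M_n\big)^{1/N}\ge c\sqrt N$ for all $N$.

(b) There is a sequence of distinct points on the unit circle with $M_n\le C\sqrt n$ for all $n$.

Thus the optimal orders of $\max_{n\le N}M_n$ and $\sum_{n\le N}M_n$ are exactly $N^{1/2}$ and $N^{3/2}$.

**Theorem 2.** The sequence in Theorem 1(b) satisfies $\kappa(V_n)\le Cn^{2/5}$ and $\Lambda_n\le Cn^{7/10}$ for all $n$.

**Theorem 3.** Every sequence of distinct complex knots satisfies $\max_{n\le N}\kappa(V_n)\ge cN^{c}$.

**Corollary 4.** For every sequence of distinct knots on the unit circle, or on $[-1,1]$, the Lebesgue constants on that set satisfy $\big(\prod_{n\le N}\Lambda_n\big)^{1/N}\ge c\sqrt N$.

*Proof.* On the circle, use (1.1). For knots $\cos\theta_j$, apply Theorem 1(a) to $e^{i\theta_1},e^{-i\theta_1},e^{i\theta_2},\dots$. The error in interpolating the Chebyshev polynomial $T_n$ is $2^{n-1}\prod_{j\le n}(x-\cos\theta_j)$. Hence $M_{2n}\le4\Lambda_n$ and $M_{2n+1}\le8\Lambda_n$. ∎

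Without nesting, the optimal Lebesgue constant is of order $\log n$. The exact exponents for $\kappa(V_n)$ and $\Lambda_n$ with nesting remain open.

### Notation

Write $e(w)=e^{2\pi iw}$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. The Poisson operator $\mathcal P_y$ on $\mathbb R/\mathbb Z$ has Fourier multiplier $e^{-2\pi|m|y}$. For $w=x+iy$ with $y\ge0$, put
$$L(w)=\log|1-e(w)|=\log2-\pi y+\tfrac12\log(\sin^2\pi x+\sinh^2\pi y).\tag{1.2}$$
This function has mean zero in $x$, and
$$L(x+iy)\le L(x+iY)+\pi Y\qquad(0\le y\le Y).\tag{1.3}$$

## 2. Proof of Theorem 1(a)

Adding a knot raises the logarithmic energy, smoothed at scale $1/N$, by at least $\log N-2\log M_{n-1}-C$. As I recall it, an identity of this kind also underlies the $N^{5/4}$ bound. The difficulty is that clusters can make the final energy large. We therefore let the smoothing scale depend on position, and choose it by minimization.

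Fix $N\ge2$ and write $z_j=e(\xi_j/N)$. On the upper half-plane define
$$h_j(w)=-\log\big(1-e((w-\xi_j)/N)\big),\qquad F_n=\sum_{j\le n}h_j .$$
For $f=\sum_{m\ge1}f_m\,e(mw/N)$, a second such series $g$, and a positive $N$-periodic function $\delta$, put
$$B_\delta(f,g)=\frac2{3\pi}\operatorname{Re}\int_0^N\!\!\int_0^\infty (y-\delta(x))_+^4\,f'''(w)\,\overline{g'''(w)}\,dy\,dx .$$
For constant $\delta=d$, Parseval's identity gives $B_d(f,g)=\operatorname{Re}\sum m f_m\overline{g_m}e^{-4\pi md/N}$. In particular,
$$B_d(f,h_j)=\operatorname{Re}f(\xi_j+2id),\qquad B_d(h_j,h_j)\ge\log\frac N{4\pi d}.\tag{2.1}$$

Let $\varepsilon\le1/2$ be a small absolute constant, fixed below. Call an $N$-periodic function $\delta$ *admissible* if
$$1\le\delta\le N^2,\qquad|\delta(x)-\delta(x')|\le\varepsilon|x-x'|^{9/10}.$$
Let $\omega$ be the probability measure $\frac1{10}a^{-11/10}da$ on $[1,\infty)$, and define
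$$Q_\delta(f)=\int B_{\delta+a}(f,f)\,d\omega(a),\qquad \Psi(f)=\min_{\delta\text{ admissible}}\Big(Q_\delta(f)-\int_0^N\delta^{-1/4}dx\Big).$$
The minimum exists by Arzelà–Ascoli. Clearly $\Psi(0)=-N$. Taking $\delta=N^2$ gives $\Psi(F_N)\le N^2\sum_{m\ge1}e^{-4\pi mN}\le1$. Since $M_0=1\le M_N$, it suffices to prove
$$\Psi(F_n)-\Psi(F_{n-1})\ge\log N-2\log M_{n-1}-C\qquad(1\le n\le N)\tag{2.2}$$
and sum over $n$.

Fix $n$ and write $F=F_{n-1}$, $h=h_n$, $\xi=\xi_n$, $A=\log M_{n-1}$. The harmonic function $D=A+1+\operatorname{Re}F$ is at least $1$. Put $D_R=D(\xi+iR)$. By Harnack's inequality, $D_R\asymp D_{R'}$ when $R\asymp R'$. Moreover,
$$D(x+iy)\le C\Big(1+\frac{|x-\xi|^2}{y^2}\Big)D_y,\qquad \iint_{|w-\xi|\le R,\ y>0}D\le CR^2D_R,\tag{2.3}$$
$$|F'''(w)|+|h'''(w)|\le C\,D(w)\,y^{-3}.\tag{2.4}$$
The first bound in (2.3) is Harnack's inequality. The second follows from the Poisson formula above each horizontal line. For $F$, (2.4) is the derivative estimate for positive harmonic functions. For $h$, it follows from the Fourier series and $D\ge1$.

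Let $\delta$ be a minimizer for $\Psi(F+h)$, and put
$$d=\delta(\xi),\qquad \Gamma=\int_d^\infty D_R\,R^{-11/10}\,dR<\infty .$$
Harnack's inequality gives
$$D_R\le C\Gamma R^{1/10}\quad(R\ge d/2),\qquad\int D_{2(d+a)}\,d\omega(a)\ge c_1\Gamma ,\tag{2.5}$$
where $c_1>0$ does not depend on $\varepsilon$.

**Step 1: freezing $\delta$.** Let $G=F+h/2$. Using $\delta$ as a competitor for $\Psi(F)$, we get
$$\tfrac12\big(\Psi(F+h)-\Psi(F)\big)\ge\int B_{\delta+a}(G,h)\,d\omega(a).$$
The weights in $B_{\delta+a}$ and $B_{d+a}$ differ by at most $4y^3|\delta(x)-d|$. They agree unless $y>\min(\delta(x),d)$, and by admissibility this condition forces $|w-\xi|\ge d/2$.

Now $h'''(w)=-2\sum_{k\in\mathbb Z}(w-\xi-kN)^{-3}$, so we may unfold the integral to the whole half-plane. Using (2.4), and then (2.3) on dyadic annuli, we obtain
$$|B_{\delta+a}(G,h)-B_{d+a}(G,h)|\le C\varepsilon\iint_{|w-\xi|\ge d/2}\frac{D(w)}{|w-\xi|^{21/10}}\le C'\varepsilon\Gamma .$$
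Here $C'$ does not depend on $\varepsilon$. Fix $\varepsilon$ so that $C'\varepsilon\le c_1/2$. By (2.1),
$$B_{d+a}(G,h)\ge D_{2(d+a)}-A-1+\tfrac12\log\frac N{4\pi(d+a)}.$$
Integrate in $a$, using (2.5) and $d+a\le2da$. This gives
$$\Psi(F+h)-\Psi(F)\ge\log N-2A+c_1\Gamma-\log d-C.\tag{2.6}$$

**Step 2: large $d$ forces large $\Gamma$.** Suppose $d>2$. The function
$$\tilde\delta(x)=\min\big(\delta(x),\ d/2+\varepsilon\operatorname{dist}(x,\xi+N\mathbb Z)^{9/10}\big)$$
is admissible. The region $U=\{(x,t):|x-\xi|\le N/2,\ \tilde\delta(x)<t<\delta(x)\}$ has positive area. By minimality of $\delta$ and (2.4),
$$\frac14\iint_Ut^{-5/4}\le Q_{\tilde\delta}(F+h)-Q_\delta(F+h)\le C\iint_U\int_t^\infty \frac{D(x+iy)^2}{y^3}\,dy\,dt\,dx .$$
In the last integral, $y\ge t\ge d/2$ and $|x-\xi|\le(y/\varepsilon)^{10/9}$. So (2.3) and (2.5) give
$$D(x+iy)\le C\Gamma y^{2/9+1/10}\le C\Gamma y^{1/3}.$$
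Therefore
$$\iint_Ut^{-5/4}\le C\Gamma^2\iint_Ut^{-4/3}\le C\Gamma^2d^{-1/12}\iint_Ut^{-5/4}.$$
Thus $\Gamma\ge cd^{1/24}$. It follows that $c_1\Gamma-\log d\ge-C$, which also holds when $d\le2$. Now (2.6) gives (2.2). ∎

## 3. A model potential

Let $\varphi=(\sqrt5-1)/2$. Any $M$ consecutive multiples of $\varphi$ are $c/M$-separated and $C/M$-dense modulo $1$. Consequently $\sum_{0<|m|\le M}\|m\varphi\|^{-2}\le CM^2$.

Let $\sigma$ be the real mean-zero distribution on $\mathbb R/\mathbb Z$ with $\hat\sigma(m)=1/(1-e(m\varphi))$ for $m\neq0$. Let $\sigma_n$ be its translate by $n\varphi$. Comparing Fourier coefficients gives
$$\sigma_n-\sigma_{n-1}=\delta_{n\varphi}-1,\tag{3.1}$$
where $\delta_x$ now denotes a point mass. The potential of $\sigma$ is
$$v(w)=\langle\sigma,L(w-\cdot)\rangle=-\operatorname{Re}\sum_{m\ge1}\frac{e(mw)}{m(1-e(m\varphi))}.$$
From (3.1) and $\operatorname{Re}\hat\sigma(m)=1/2$ we get
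$$v(w-n\varphi)-v(w)=\sum_{j=1}^nL(w-j\varphi),\qquad v(w)+v(-\bar w)=L(w).\tag{3.2}$$
In particular, $v(w+\varphi)=-v(-\bar w)$, and $v(iy)=\frac12\log y+O(1)$ for $y\le1$.

By (3.2), the potential of the knots $e(j\varphi)$ is a difference of two copies of $v$. We show here that each copy is at most $\frac12\log n+C$ in absolute value at height $1/n$. In §4 we move the knots so that only one copy remains.

**Lemma 5.** $\|\mathcal P_y\sigma\|_\infty\le C/y$ and $|\nabla v(x+iy)|\le C/y$.

*Proof.* For $y\ge1$, the first bound follows from the Fourier series. For $y<1$, put $M=\lceil1/y\rceil$. By (3.1) and separation, $|\mathcal P_y(\sigma_b-\sigma)|\le C/y$ for $0\le b<M$. The average of these $\sigma_b$ has Fourier coefficients $O(M^{-1}\|m\varphi\|^{-2})$, so its Poisson integral is $O(M^{-1}y^{-2})$. This proves the first bound.

Since $\partial_yv=\pi\mathcal P_y\sigma$, interior estimates give $|\partial_x\partial_yv|\le C/y^2$. Integrating from $y$ to $\infty$ bounds $\partial_xv$. ∎

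Let $S_N=\prod_{r=1}^N|2\sin\pi r\varphi|$ be the Sudler product. Let $f_i$ be the Fibonacci numbers, with $f_1=f_2=1$. We use the following result of Aistleitner, Technau and Zafeiropoulos [12, Theorem 1 and Corollary 1], written with $t=\sqrt5\,\varepsilon$ in their notation.

> Uniformly for $-\varphi^2\le t\le\varphi$, as $i\to\infty$,
> $$g_i(t):=\prod_{r=1}^{f_i}\big|2\sin\pi\big(r\varphi-(-\varphi)^it\big)\big|\ \longrightarrow\ g(t):=(1+\varphi)(1+t)\prod_{r\ge1}\frac{b_r^2-(1+2t)^2}{b_r^2-5},$$
> where $b_r=2\sqrt5\,r+1-2\{r\varphi\}$.

The first assertion of the next lemma, and the decomposition used to prove it, are due to Grepstad, Kaltenböck and Neumüller [13].

**Lemma 6.** We have $S_N\ge c$. Moreover, for $0<y\le\min(1,Y)$,
$$\sum_{0\le N\le1/y,\ \|N\varphi\|\le Y}S_N^{-2}\le C(Y/y)^{2/5}.$$

*Proof.* Write $N=\sum_{i\in I}f_i$ in Zeckendorf form, with indices at least $2$ and gaps at least $2$. Since $f_i\varphi\equiv-(-\varphi)^i$ modulo $1$,
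$$S_N=\prod_{i\in I}g_i(t_i),\qquad t_i=\sum_{j\in I,\ j>i}(-\varphi)^{j-i}\in[-\varphi^2,\varphi].$$
The same congruence shows that
$$\|N\varphi\|\ge\varphi^{1+\min I}.\tag{3.3}$$
If the next index after $i$ is $i+d$, then $t_i=(-\varphi)^d(1+t_{i+d})$. So $t_i\ge0$ for even $d$, and $t_i\ge-\varphi^{d-1}$ for odd $d$. For the largest index, $t_i=0$.

The first four values of $b_r^2$ are less than $18,90,162,323$. Hence
$$g(0)>1.618\cdot\tfrac{17}{13}\cdot\tfrac{89}{85}\cdot\tfrac{161}{157}\cdot\tfrac{322}{318}>2.29 .$$
The function $g$ is log-concave and $g(\varphi)=(1+\varphi)^2$, so $g>2.29$ on $[0,\varphi]$. On $[-\varphi^2,0]$, the formula gives $g(t)\ge(1+t)g(0)$.

Put $w_d=1$ for even $d$, and $w_d=(1-\varphi^{d-1})^{-2}$ for odd $d\ge3$. For $i$ beyond some absolute $i_0$, we obtain
$$g_i(t_i)^{-2}\le w_d/5.2<1,$$
with $w_d$ read as $1$ for the largest index. For $i\le i_0$, every sine in $g_i(t_i)$ is $\pm\sin\pi N'\varphi$ for an integer $N'$ whose least index is at most $i_0$. By (3.3), these boundedly many factors are bounded below. This proves $S_N\ge c$.

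Let $\lambda=1.21<\varphi^{-2/5}$. Separating $\sum_{d\ge2}\lambda^{-d}$ from the excess at $d=3$, $d=5$ and odd $d\ge7$, we find
$$\sum_{d\ge2}w_d\lambda^{-d}<3.936+0.914+0.144+0.102<5.1 .$$
By (3.3), the nonzero $N$ in our sum have $I\subset[l,k]$, where $\varphi^l\le CY$ and $\varphi^{-k}\le C/y$. If $\min I=i$, the gaps sum to at most $k-i$. The sum is therefore at most
$$1+C\sum_{i=l}^k\lambda^{k-i}\sum_{s\ge0}(5.1/5.2)^s\le C(Y/y)^{2/5}.\qquad∎$$

**Lemma 7.** Let $0<y\le Y\le1$ and $x_0\in\mathbb R$. For $|x-x_0|\le Y$, put $\Delta(x)=v(x+iy)-v(x_0+iY)$. Then
$$|\Delta(x)|\le\tfrac12\log(Y/y)+C,\qquad\frac1Y\int_{|x-x_0|\le Y}e^{\pm2\Delta(x)}dx\le C(Y/y)^{2/5}.$$

*Proof.* Since $v(w+\varphi)=-v(-\bar w)$, it suffices to bound $\Delta$ and $e^{2\Delta}$ from above.

Choose $0\le m\le1/Y$ with $\|x_0+m\varphi\|\le CY$. Write $x+iy\equiv w-m\varphi$ with $|w|\le CY$. By (3.2), (1.3) and Lemma 5,
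$$v(w-m\varphi)-v(w)\le v(iY-m\varphi)-v(iY)+C.$$
Using also $L(w)\le\log Y+C$, we deduce
$$\Delta(x)\le v(w)-v(iY)+C\le\tfrac12\log Y-v(-\bar w)+C.$$

Next choose $0\le N\le1/y$ with $\|\operatorname{Re}w-N\varphi\|\le Cy$. The same three facts give
$$v(-\bar w)\ge v(iy-N\varphi)-C\ge\tfrac12\log y+\log S_N-C.$$
Thus $e^{2\Delta(x)}\le C(Y/y)S_N^{-2}$. Each $N$ that occurs satisfies $\|N\varphi\|\le CY$ and serves a set of $x$ of measure $O(y)$. Lemma 6 gives both claims. ∎

## 4. The construction

**Proposition 8.** There are $x_1,x_2,\dots\in\mathbb R/\mathbb Z$ such that, for every $n$, the points $x_1,\dots,x_n$ are $c/n$-separated and
$$u_n(w):=\sum_{j\le n}L(w-x_j)=v(w-n\varphi)+O(1)\qquad(\operatorname{Im}w\ge1/n).\tag{4.1}$$

*Proof.* We identify finite sets with their counting measures. For a periodic distribution $\nu$ of mean zero, put
$$\|\nu\|_*=\inf\{\|g\|_\infty:\ g\text{ periodic},\ g''=\nu\}.$$
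We use the following *local bound*. A measure on an interval with zero mass and zero first moment has a second primitive supported in that interval. This primitive is bounded by the length of the interval times the total variation.

Let $\rho_n=n+(2\mathcal P_y-\mathcal P_{2y})\sigma_n$, where $y=C_1/n$. By Lemma 5, we can fix $C_1$ so that $0.9n\le\rho_n\le1.1n$. The distribution $\rho_n-n-\sigma_n$ is the second derivative of
$$\int_0^y\!\!\int_0^y\mathcal P_{s+t}\sigma_n\,ds\,dt=O(1/n).$$
Divide the circle into $n$ arcs of $\rho_n$-mass one, and let $B_n$ be the set of their barycentres. Its gaps lie between $1/(1.1n)$ and $1/(0.9n)$. By the local bound, $\|B_n-n-\sigma_n\|_*\le C/n$.

Call an $n$-point set $X$ *good* if it is $1/(4n)$-separated and
$$\|X-n-\sigma_n\|_*\le C_0/n.\tag{4.2}$$
The absolute constants $C_0$, $R$ and $H$ will be fixed in that order. We start with the good set $B_H$, listed in any order.

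Suppose that $X=\{x_1,\dots,x_n\}$ is good and $n\ge H$. Choose an even $k$ such that $q=f_k$ lies in $[100n,300n]$. We add $q$ points so that the new set is good, and then order them. In Steps 1–4 we dilate the circle to length $q$, which multiplies $\|\cdot\|_*$ by $q$.

**Step 1: a preliminary set.** The gaps of $B_{n+q}$ now lie in $[0.9,1.12]$, and the points of $X$ are at least $25$ apart. For each point of $X$, move the nearest barycentre onto it, and move the third barycentre to its right by the opposite amount. Each move has length at most $0.56$.

The result is a disjoint union $X\cup Z$ which is $1/3$-separated. Here $|Z|=q$, and the gaps of $Z$ are at most $3$. By the local bound,
$$\|X+Z-B_{n+q}\|_*\le C,\tag{4.3}$$
with $C$ independent of $C_0$.

**Step 2: comparison with multiples of $\varphi$.** Put $p=f_{k-1}$. Then $p^2\equiv1\pmod q$, and $\varphi=p/q+\lambda/q^2$ with $|\lambda|<1$. For $r\in\mathbb Z$, let $j(r)\in\{1,\dots,q\}$ be congruent to $rp$ modulo $q$, and set
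$$\tau_r=j(r)/q,\qquad \alpha_r=qn\varphi+r+\lambda\tau_r .$$
The sequence $\alpha_r$ is increasing, and $\alpha_r\equiv q(n+j(r))\varphi\pmod q$. Let $K$ be the set of these points modulo $q$. By (3.1), (4.2) and (4.3), we have $Z-K=g''$ with $|g|\le C(1+C_0)$.

Lift $Z$ to an increasing sequence with $\zeta_{r+q}=\zeta_r+q$. Choose the indexing so that the mean $\theta$ of $\zeta_r-\alpha_r$ satisfies $|\theta|\le1$. Then
$$g'(x)=\theta+\sum_r(\mathbf 1_{x\ge\zeta_r}-\mathbf 1_{x\ge\alpha_r}).$$
On unit intervals, $g'$ has bounded mean and bounded oscillation, so it is bounded. Hence $\zeta_r-\alpha_r$ is bounded. Integrating the displayed formula then shows that the $q$-periodic sequence defined by
$$s_0=0,\qquad s_{r+1}-s_r=\zeta_r-\alpha_r-\theta$$
satisfies $|s_r|\le R$, where $R$ depends only on $C_0$.

**Step 3: matching barycentres.** Fix an integer $H\ge100+6R$. Partition $\{0,\dots,q-1\}$ into *cells* of $H$ consecutive indices, the last cell having between $H$ and $2H$. Extend the partition periodically.

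At the first index $a$ of each cell, choose $b\ge a$ so that
$$t_a:=\zeta_b-\zeta_{a-1}+s_a-R-1\in[0,3].$$
This is possible because the gaps are at most $3$. Since they are at least $1/3$, we have $b<a+H-1$. Exchange the labels of $\zeta_{a-1}$ and $\zeta_b$.

After these disjoint exchanges, the sum of $\zeta_r-\alpha_r-\theta$ over a cell $[a,a')$ equals $t_{a'}-t_a$. Translate each point of that cell by $-(t_{a'}-t_a)/(a'-a)$. The resulting points $\tilde\zeta_r$ satisfy
$$\sum_{r\in\text{cell}}(\tilde\zeta_r-\alpha_r-\theta)=0\quad\text{for every cell}.\tag{4.4}$$

Each translation has length at most $0.03$, so $X\cup\{\tilde\zeta_r\}$ is $1/4$-separated. The translations sum to zero over the circle. Their sum over the points of any arc is at most $15$ in absolute value, because complete cells telescope and at most four cells are split. So they change the set by an amount bounded in $\|\cdot\|_*$ *independently of $C_0$, $R$ and $H$*.

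Together with (4.3), this shows that the new set is good if $C_0$ is a sufficiently large absolute constant. From now on, implied constants may depend on $C_0$, $R$ and $H$.

**Step 4: ordering.** For a permutation $\pi$ preserving each cell, set
$$x_{n+j(r)}=\tilde\zeta_{\pi(r)}/q,\qquad d_r=\tilde\zeta_{\pi(r)}-\alpha_r=O(1).$$
We find $\pi$ and bounded numbers $c_\tau$ such that
$$\sum_{r\in I,\ \tau_r\le\tau}d_r=c_\tau|I|+O(|I|^{3/4})\tag{4.5}$$
for all $\tau\in[0,1]$ and all intervals $I\subset\{0,\dots,q-1\}$. The estimate then also holds for cyclic intervals.

First let $\pi$ be uniformly random, and put $\bar d_r=\mathbb E\,d_r$. By (4.4), $\bar d_r$ equals $\theta-\alpha_r$ plus the cell average of $\alpha$. We have $\tau_{r+1}\equiv\tau_r+p/q$ modulo $1$. So, outside the last cell and on each residue class modulo $H$, $\bar d_r$ is a function of $\tau_r$ of bounded size and variation.

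Also $\tau_r\equiv r\varphi+O(1/q)$, and $H\varphi$ is a quadratic irrational. Hence the $\tau_r$ with $r\in I$ in a fixed class have unnormalized discrepancy $O(\log 2|I|)$ [14, Ch. 2]. Koksma's inequality now gives (4.5) for $\bar d_r$.

We remove the randomness by the method of Beck and Fiala [15]. Number the cells, and group them into dyadic blocks of $2^l$ cells for each $l\ge0$. Put $m_l=\lceil2^{l/2}\rceil$. Give each cell a probability vector on its permutations, initially uniform. To a block $B$ of level $l$, attach the $m_l$ affine functions
$$\sum_{r\in B,\ \tau_r\le i/m_l}(\mathbb E\,d_r-\bar d_r),\qquad1\le i\le m_l,$$
of these vectors. All are initially zero.

Call a cell *floating* if its vector is not a point mass. Call a level-$l$ block *active* if it has more than $2(l+1)^2m_l$ floating cells. If $f>0$ cells float, the active blocks carry at most $\sum_lf/(2(l+1)^2)<f$ functions. The current point lies in the relative interior of a face of dimension at least $f$ of the product of simplices. We can therefore move within this face, keeping all active functions zero, until another coordinate vanishes. Repeat until no cell floats.

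Once a block is inactive, its functions change by only $O((l+1)^2m_l)$. By the discrepancy bound, only $O(2^{l/2})$ of its indices have $\tau_r$ between two consecutive thresholds. So, for every $\tau$,
$$\sum_{r\in B,\ \tau_r\le\tau}(d_r-\bar d_r)=O\big((l+1)^22^{l/2}\big).$$
Apart from $O(1)$ indices, $I$ is a union of at most two blocks of each level $l\le\log_2|I|$. This proves (4.5).

**Step 5: the potential.** Let $t=n+\tau q$ be an integer in $[n,n+q]$, and let $w=(x+i/2)/q$. Put $\psi(x)=L((x+i/2)/q)$. For $|x|\le q/2$,
$$|\psi'(x)|\le \frac C{1+|x|},\qquad|\psi''(x)|\le\frac C{1+x^2}.$$
By (3.2) and Taylor's formula,
$$u_t(w)-u_n(w)-v(w-t\varphi)+v(w-n\varphi)=-\sum_{r\bmod q}d_r\mathbf 1_{\tau_r\le\tau}\,\psi'(x-qn\varphi-r)+O(1).$$
Subtracting $c_\tau$ from each coefficient costs $O(1)$, since $\psi'$ has mean zero and bounded variation. Now sum by parts outwards from $r\approx x-qn\varphi$. By (4.5), the sum is $O(1+\sum_{m\ge1}m^{3/4-2})=O(1)$.

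By (4.2) and two integrations by parts, $u_n(w)-v(w-n\varphi)=O(q/n)=O(1)$. Thus $u_t(w)-v(w-t\varphi)=O(1)$ at height $1/(2q)$. The maximum principle extends this to all greater heights, and $1/(2q)\le1/t$.

Iterating proves (4.1) for all indices at least $H$, and the finitely many smaller indices are trivial. Separation holds because $n+q\le301t$. ∎

## 5. Proofs of Theorems 1(b) and 2

Take $z_j=e(x_j)$ from Proposition 8, and put $a(x)=\exp u_n(x+i/n)$. By (1.3), (4.1) and Lemma 7 with $Y=1$,
$$|p_n(e(x))|\le e^\pi a(x)\le C\sqrt n .$$
This proves Theorem 1(b).

Applying (1.3) to all factors but the $j$th gives
$$\frac{|p_n(e(x))|}{|e(x)-z_j|}\le\frac{Ca(x)}{\|x-x_j\|+1/n}.$$
By (1.2), $L(x+i/n)-L(x)\le C/(n\|x\|)^2$. Separation therefore gives $|p_n'(z_j)|\ge cn\,a(x_j)$. So the Lagrange basis polynomials satisfy
$$|\ell_j(e(x))|\le\frac{C\,a(x)/a(x_j)}{1+n\|x-x_j\|}\le C\sum_Y\frac{\mathbf 1_{\|x-x_j\|\le Y/2}}{nY}\,\frac{a(x)}{a(x_j)},\tag{5.1}$$
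where $Y$ runs over the powers of $2$ in $[1/n,1]$.

For an arc $J$ of radius $Y$ and centre $x_J$, put $a_J=\exp v(x_J-n\varphi+iY)$. By (4.1) and Lemma 5, $a$ varies by a bounded factor over distances $1/n$. Hence Lemma 7 gives, for every $c/n$-separated set $E\subset J$,
$$\sup_J\frac a{a_J}\le C(nY)^{1/2},\qquad\sum_{x\in E}\Big(\frac{a(x)}{a_J}\Big)^{\pm2}\le C(nY)^{7/5}.\tag{5.2}$$
Sum (5.1) over $j$, using arcs centred at $x$ and the Cauchy–Schwarz inequality:
$$\Lambda_n\le C\sum_Y(nY)^{-1}(nY)^{1/2}(nY)^{6/5}\le Cn^{7/10}.$$

The matrix $(\ell_j(e(k/n)))_{k,j}$ is the Fourier matrix times $V_n^{-1}$, so its norm is $\sqrt n\,\|V_n^{-1}\|$. For each $Y$, use the arcs of radius $Y$ centred at multiples of $Y$. They have bounded overlap, and any two points within distance $Y/2$ lie in a common arc.

The $Y$-term of (5.1) is therefore dominated entrywise by a sum of rank-one blocks with bounded overlap. By (5.2), each block has norm at most $C(nY)^{-1}(nY)^{7/5}$. Summing over $Y$ gives $\sqrt n\,\|V_n^{-1}\|\le Cn^{2/5}$.

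Finally, the large sieve [16] gives $\|V_n\|^2\le n+1/s$ when the $x_j$ are $s$-separated. So $\|V_n\|\le C\sqrt n$, and Theorem 2 follows. ∎

## 6. Proof of Theorem 3

Here we need a version of Beck's theorem for an integral norm. The proof is a Markov-chain variant of Halász's Riesz product method [17].

**Proposition 9.** Let $N$ be a large power of $4$. Let $x_j\in\mathbb R$ and $0\le s_j\le N^{-1/2}/2$. For real $0\le t<N$, put $U_t(x)=\sum_{1\le j\le t}L(x-x_j+is_j)$. Then $\int_0^1e^{U_t}dx\ge N^c$ for some $t$.

*Proof.* Let $\beta>0$ be a small absolute constant. Put $\eta=\beta/32$ and $y_l=\beta4^{-l}$. Let $m\asymp\log N$ be the largest integer with $y_m\ge N^{-1/2}$. For $1\le l\le m$, define
$$\bar A_l=\tfrac12(I+\mathcal P_{y_l}),\qquad k_{l,j}=(I-\mathcal P_{y_l})\bar A_{l+1}\cdots\bar A_m\,L(\cdot-x_j+is_j).$$
Each $k_{l,j}$ is a convex combination of functions $L(x-x_j+is)-L(x-x_j+is+iy_l)$ with $0\le s\le y_l$. By (1.2),
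$$0\le\pi y_l-k_{l,j}(x)\le Cy_l^2\|x-x_j\|^{-2}.$$
As $k_{l,j}$ has mean zero, it follows that $\|k_{l,j}\|_1\le2\pi y_l$.

Divide $[0,N)$ into *level-$l$ intervals* $T$ of length $4^l$. Let $r_l(t)$ be $-1$ on the first half of each, and $+1$ on the second half. The weights $w_j=\int_{T\cap[j,\infty)}r_l\,dt$ are nonnegative, vanish for $j\notin T$, and sum to $16^l/4$.

The points at distance at least $4^{-l-1}$ from all $x_j$, $j\in T$, form a set of measure at least $1/2$. On this set each such $k_{l,j}$ has integral at least $\pi y_l/2-C\beta y_l\ge y_l$. So, with $\chi_T=\operatorname{sign}\sum_jw_jk_{l,j}$,
$$\int\chi_T\sum_jw_jk_{l,j}\,dx\ge16^ly_l/4.\tag{6.1}$$

For fixed $t$, define a Markov chain on $\mathbb R/\mathbb Z$, starting with $X_0$ uniform. At step $l$, let $T$ be the level-$l$ interval containing $t$. With probability $\frac12(1-\eta r_l(t)\chi_T(X_{l-1}))$, jump according to the Poisson kernel at height $y_l$. Otherwise stay. The transition operator is
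$$A_l=\bar A_l+\tfrac12\eta\,r_l(t)\,\chi_T\,(I-\mathcal P_{y_l}).$$
With fair coins, $X_m$ would be uniform. By the chain rule, the relative entropy of $X_m$ with respect to the uniform law is at most $m\eta^2$. Jensen's inequality then gives
$$\log\int e^{U_t}dx\ge\mathbb E\,U_t(X_m)-m\eta^2.\tag{6.2}$$

Let $q_l(t,x)$ be the density of $X_l$. Telescoping $A_1\cdots A_m-\bar A_1\cdots\bar A_m$ and using $\int U_t=0$, we get
$$\mathbb E\,U_t(X_m)=\frac\eta2\sum_{l=1}^mr_l(t)\int q_{l-1}(t,x)\,\chi_T(x)\sum_{j\le t}k_{l,j}(x)\,dx.\tag{6.3}$$
Also,
$$q_{l-1}-1=\sum_{i<l}A_{l-1}^*\cdots A_{i+1}^*(A_i^*1-1).$$
The $i$th term is bounded by $\eta2^{l-1-i}$. It equals $r_i(t)$ times a function that is constant in $t$ on each level-$i$ interval. Consequently $\int_{T\cap[j,\infty)}r_l(q_{l-1}-1)\,dt$ vanishes for $j\notin T$, and is at most $\eta4^l$ in absolute value for $j\in T$.

By (6.1), the integral over $T$ of the $l$th summand in (6.3) is therefore at least
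$$16^ly_l\big(\tfrac14-2\pi\eta\big)\ge\beta|T|/8 .$$
Averaging (6.2) over $t$ gives the lower bound $m(\eta\beta/16-\eta^2)=m\eta^2\ge c\log N$. ∎

*Proof of Theorem 3.* We may assume that $N$ is a large power of $4$ and that $\kappa(V_N)\le N^{1/8}$. The first column of $V_N$ has norm $\sqrt N$. So all singular values, and hence all row norms, lie in $[N^{3/8},N^{5/8}]$.

It follows that $|z_j|^{N-1}\le N^{5/8}$ and $1-|z_j|^2\le N^{-3/4}$. In particular, $|z_j|\le2$ and
$$s_j:=\frac{|\log|z_j||}{2\pi}\le \frac{N^{-1/2}}2 .$$
Write $z_j=|z_j|e(x_j)$. Then $\log|e(x)-z_j|\ge L(x-x_j+is_j)$. Proposition 9 gives an $n<N$ with $\|p_n\|_{L^2}\ge\|p_n\|_{L^1}\ge N^c$, and (1.1) completes the proof. ∎
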